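# On rationality of conic bundles in arbitrary characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X\to S$ be a three-dimensional standard conic bundle with discriminant $\Delta$. We prove that $X$ is irrational whenever $2K_S+\Delta$ is pseudo-effective, over an algebraically closed field of any characteristic, two included (a positive solution of a conjecture of Shokurov). Over $\mathbb C$ this was recently deduced by Cavenaghi, Katzarkov, Pomerleano and Zhang from results that rest on weak factorization and on Iritani's blow-up formula. Our proof uses neither. It depends instead on a splitting theorem for the quantum algebra of an arbitrary birational morphism of smooth threefolds.

**Contents.** 1. Introduction. 2. Preliminaries. 3. The quantum algebra of a birational morphism. 4. Lines in the fibers. 5. The quantum algebra over the base surface. 6. The case where $2K_S+\Delta$ is nef. 7. The case where $2K_S+\Delta$ is not nef. 8. The rationality criterion.

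## 1. Introduction

This paper is concerned with the rationality problem for threefolds fibered in conics. The ground field $k$ is algebraically closed, of arbitrary characteristic $p\ge 0$.

**(1.1) Definition.** A *standard conic bundle* is a flat morphism $\pi\colon X\to S$ from a smooth projective threefold to a smooth projective surface such that

1. every fiber is a plane conic and the general fiber is smooth,
2. $\rho(X)=\rho(S)+1$.

We denote by $\Delta$ its discriminant divisor (see (2.2)). For $p=2$ this divisor can be non-reduced, and we allow this.

Shokurov conjectured that $X$ is irrational if $|2K_S+\Delta|\ne\emptyset$ [Sho84, Conj. 10.3]; see also [Isk87] and the survey [Pro18]. When $S$ is a minimal rational surface and $p\neq 2$, this follows from the theory of Prym varieties [Bea77], [Sho84]. For arbitrary $S$, Iskovskikh proposed to decompose a birational map into elementary links [Isk96]. This leads to the singular conic bundles studied by Mori and Prokhorov [MP08], and a weak form of the conjecture was obtained by this method in [PS26]. The full conjecture over $\mathbb C$ was proved in [CKPZ26] by means of quantum cohomology.

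Our main result removes the restriction on the ground field.

**(1.2) Theorem.** *Let $\pi\colon X\to S$ be a standard conic bundle over an algebraically closed field of any characteristic. If $2K_S+\Delta$ is pseudo-effective, then $X$ is not rational.*

**(1.2.1) Example.** Let $p\ne2$. Let $S$ be the blow-up of $\mathbb P^2$ at the nodes of an irreducible nodal sextic with $n\le 9$ nodes, and let $\Delta$ be the proper transform of the sextic. Each connected étale double cover of $\Delta$ comes from a standard conic bundle $X\to S$ [AM72]. Since $2K_S+\Delta\sim0$, the threefold $X$ is irrational. For $n\ge6$ the Prym variety has dimension at most $3$ and gives no obstruction. For $n=9$ it is zero.

Combining (1.2) with the classical constructions of rational conic bundles, we get the following criterion.

**(1.3) Theorem.** *Let $\pi\colon X\to S$ be a standard conic bundle over a rational surface. If $X$ is rational, then $|2K_S+\Delta|=\emptyset$. Conversely, if $|2K_S+\Delta|=\emptyset$, then one of the following holds:*

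1. *$X$ is rational;*
2. *$p_a(\Delta)=6$ and $\pi$ is fiberwise birational to a standard conic bundle over $\mathbb P^2$ with discriminant of degree $5$.*

The second case cannot be omitted, since it contains the smooth cubic threefolds [CG72], [Mur73]. We do not study it further.

The method also distinguishes irrational conic bundles from each other.

**(1.4) Theorem.** *Let $X\to S$ and $X'\to S'$ be standard conic bundles such that $2K_S+\Delta$ and $2K_{S'}+\Delta'$ are nef. If $X$ and $X'$ are birational and separably rationally connected, then $\rho(S)=\rho(S')$.*

**(1.5) Comments on the approach.** The use of quantum multiplication as an obstruction to rationality is due to Katzarkov, Kontsevich, Pantev and Yu [KKPY25]. In the form given by Cai [Cai26], their obstruction implies that the local factors of the even quantum cohomology of a complex rational threefold have dimension at most $2$. In [CKPZ26] it is shown that the fiberwise quantum algebra of $X/S$ is a product of two copies of the cohomology of $S$, and that one copy does not split further if $2K_S+\Delta$ is nef. We take this plan from those papers.

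There the comparison of $X$ with $\mathbb P^3$ rests on weak factorization [AKMW02] and on the blow-up formula [Iri23], both proved in characteristic zero. We avoid comparing $X$ with $\mathbb P^3$ step by step. Instead we choose one threefold $Y$ with morphisms
$$\mathbb P^3\longleftarrow Y\longrightarrow X,$$
where the first is a composition of smooth blow-ups and the second is an arbitrary birational morphism. We then degenerate the quantum algebra of $Y$ in two ways.

The first degeneration shows that all local factors have dimension at most $2$. The second produces a factor of dimension $\rho(S)+2$. As nothing is known about the structure of $Y\to X$, the computation of [CKPZ26] has to be replaced by one on $Y$. The tools for this are Theorem (3.1), Proposition (4.2) and the Poisson bracket of (2.7). Degenerations of the Novikov variables were applied to blow-ups of points by Bayer [Bay04].

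## 2. Preliminaries

**(2.1) Notation.** For a smooth projective variety $V$, let $N^*(V)=\bigoplus N^i(V)$ be the ring of cycles with rational coefficients modulo numerical equivalence. The class of a point is denoted by $\mathrm{pt}$ or $\mathrm{pt}_V$. We often omit the symbol of pull-back.

If $\dim V=3$, multiplication by an ample class is an isomorphism $N^1(V)\to N^2(V)=N_1(V)$ by the Hodge index theorem. Thus $N^*(V)$ has dimension $2+2\rho(V)$ and is generated by divisors. The ring of a surface is also generated by divisors.

**(2.2) Conic bundles** (see [Tan23]). A standard conic bundle is defined, in the bundle of lines of a rank $3$ bundle $\mathcal E$, by a quadratic form $\phi\colon\mathcal E\to\mathcal L$ with values in a line bundle. If locally
$$\phi=ax^2+by^2+cz^2+dyz+exz+fxy,$$
then $\Delta$ is the divisor of the section
$$4abc+def-ad^2-be^2-cf^2 \tag{2.2.1}$$
of $\mathcal L^{3}\otimes(\det\mathcal E)^{-2}$. Condition (2) of (1.1) means that the preimage of every irreducible curve in $S$ is irreducible.

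Put $h:=-K_{X/S}$. Then $\pi_*h=2$ and $\pi_*h^2\equiv-\Delta$. By the projection formula and a count of dimensions, $N^*(X)$ is a free $N^*(S)$-module with basis $1,h$, and
$$h^2=-\tfrac12\Delta\cdot h+c_0\,\mathrm{pt}_S,\qquad c_0\in\mathbb Q. \tag{2.2.2}$$

**(2.3) Resolution.** We use two theorems of Cossart and Piltant [CP08], [CP09] (of Hironaka if $p=0$).

1. A projective threefold has a projective resolution which is an isomorphism over the smooth locus.
2. A nonzero ideal on a smooth projective threefold becomes invertible after a sequence of blow-ups with smooth centers. Hence such a sequence resolves the indeterminacy of any rational map to a projective variety.

**(2.4) Stable maps.** Let $\overline M_n(V,\gamma)$ be the stack of $n$-pointed stable maps of genus $0$ and class $\gamma\in N_1(V)$. It is a proper Artin stack with finite stabilizers [AO01]. For $p>0$ it need not be Deligne–Mumford, but it is still representable over the stack of prestable curves. For this reason Behrend's construction of virtual classes [Beh97] extends to all characteristics, using the intersection theory of [Kre99] and [Man12]. This is carried out in [Pom11], together with proper push-forward on rational Chow groups. We need the following standard properties.

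1. The class $[\overline M_n(V,\gamma)]^{\rm vir}$ has dimension $\dim V-3-K_V\cdot\gamma+n$. It is defined by the obstruction theory $R\Gamma(C,T_V|_C)$ relative to prestable curves. So it is local on the stack and compatible with étale maps of targets. On the unobstructed locus it is the fundamental class.
2. Virtual classes are compatible with flat pull-back under forgetting a marked point.
3. Let $\iota$ be the inclusion in $\overline M_{0,n}$ of the boundary stratum of a stable tree. Then $\iota^![\overline M_n(V,\gamma)]^{\rm vir}$ is a sum over the distributions of $\gamma$ among the vertices. Each term is the image under gluing of the product of the virtual classes of the vertices, pulled back by the diagonals at the edges.

**(2.5) Quantum algebras.** Let $Y$ be a smooth projective threefold and put $c_1:=-K_Y$. Let $\Lambda$ be the ring of formal series $\sum c_\gamma Q^\gamma$, where $c_\gamma\in\mathbb Q$ and $\gamma$ runs over the integral classes in $\overline{NE}(Y)$. It is a local domain. Let $\mathbb K$ be an algebraic closure of its fraction field. Note that $\mathbb K$ has characteristic zero.

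Correspondences respect numerical equivalence, so the formula
$$a*b=\sum_\gamma Q^\gamma\,\mathrm{ev}_{3*}\bigl(\mathrm{ev}_1^*a\cdot \mathrm{ev}_2^*b\cap[\overline M_3(Y,\gamma)]^{\rm vir}\bigr)$$
defines a product on $N^*(Y)\otimes\Lambda$. By (2.4) it is commutative and associative with unit $1$, and the intersection pairing satisfies $(a*b,c)=(a,b*c)$. It is homogeneous if $\deg Q^\gamma=c_1\cdot\gamma$. For a divisor $D$ we have
$$D*a=D\cdot a+\sum_{\gamma\ne0}(D\cdot\gamma)\,Q^\gamma\,T_\gamma(a),\qquad T_\gamma(a):=\mathrm{ev}_{2*}\bigl(\mathrm{ev}_1^*a\cap[\overline M_2(Y,\gamma)]^{\rm vir}\bigr), \tag{2.5.1}$$
and $T_\gamma(D)=(D\cdot\gamma)\,\mathrm{ev}_*[\overline M_1(Y,\gamma)]^{\rm vir}$. By (2.1) and Nakayama's lemma, this algebra is generated by divisors.

Let $g\colon Y\to X$ be a morphism onto a smooth projective variety. The classes with $g_*\gamma=0$ form a face of $\overline{NE}(Y)$. Hence the series supported on them form a subring $\Lambda_g\subset\Lambda$ which is also a quotient of $\Lambda$. Keeping only these classes, we get an algebra structure on $N^*(Y)\otimes\Lambda_g$.

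Let $A_g$ be the $\mathbb K$-algebra obtained from it by extension of scalars. If $X$ is a point, we write $A(Y)$. By (2.5.1), classes pulled back from $X$ act on $A_g$ by the ordinary intersection product. In particular, $g^*\colon N^*(X)_{\mathbb K}\to A_g$ is a ring homomorphism.

A *point* of a finite algebra over a field will mean a geometric point of its spectrum. Its *multiplicity* is the dimension of the corresponding local factor.

**(2.6) Specialization.** Let $f$ be a composition $Y\xrightarrow{g}X\to S$, and let $H$ be a Cartier divisor on $X$ which is ample over $S$. The substitution
$$\tau\colon\Lambda_f\to\mathbb K[[t]],\qquad Q^\gamma\mapsto t^{H\cdot\gamma}Q^\gamma,$$
is an injective homomorphism. It gives a finite free $\mathbb K[[t]]$-algebra $A_{f,t}$ with special fiber $A_g$. Since $\tau$ is injective, the points of the generic fiber can be identified with those of $A_f$, with the same multiplicities.

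Thus each point of $A_f$ *specializes* to a point of $A_g$. The multiplicity of a point of $A_g$ is the sum of the multiplicities of the points specializing to it.

For $D\in N^1(Y)$ define a derivation of $\Lambda$ by $\partial_DQ^\gamma=(D\cdot\gamma)Q^\gamma$. Let $\Lambda'$ be a ring containing $\Lambda_f$ to which the $\partial_D$ extend as commuting derivations, linearly in $D$. (Here $f$ may be constant.) The polynomial ring $\Pi:=\Lambda'\otimes\operatorname{Sym}N^1(Y)$ has a Poisson bracket and a derivation $\theta$ given by
$$\{D,c\}=\partial_Dc,\qquad \{D,D'\}=\{c,c'\}=0,\qquad \theta(D)=D,\qquad\theta(c)=\partial_{c_1}c,$$
where $c,c'\in\Lambda'$. The next fact is well known.

**(2.7) Lemma** (cf. [GK95], [HMT09]). *Let $B$ be a direct factor of the algebra $(N^*(Y)\otimes\Lambda_f)\otimes_{\Lambda_f}\Lambda'$, and let $I_B$ be the kernel of the surjection $\Pi\to B$. Then $\theta(I_B)\subset I_B$ and $\{I_B,I_B\}\subset I_B$.*

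*Proof.* By homogeneity, $\theta$ descends to a derivation of the whole algebra. A derivation preserves direct factors, which gives the first inclusion.

The operators $\nabla_D=z\partial_D+D*$ on $N^*(Y)\otimes\Lambda'[z]$ commute by (2.5.1) and associativity. For $F\in\Pi$, let $\hat F$ be the operator obtained by writing the coefficients on the left and replacing each $D$ by $\nabla_D$. Modulo $z$ it is multiplication by the image of $F$. Moreover,
$$[\hat F,\hat G]\equiv z\,\widehat{\{F,G\}}\pmod{z^2}.$$
If $F$ and $G$ vanish in the whole algebra, then $\hat F$ and $\hat G$ are divisible by $z$. Their commutator is then divisible by $z^2$, so $\{F,G\}$ vanishes in the algebra too.

For $F,G\in I_B$, apply this to $sF$ and $sG$, where $s\in\Pi$ represents the idempotent of $B$. Since $\{sF,sG\}\equiv s^2\{F,G\}$ modulo $(F,G)$, we get $\{F,G\}\in I_B$. ∎

## 3. The quantum algebra of a birational morphism

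In this section $g\colon Y\to X$ is a birational morphism of smooth projective threefolds. Let $E_1,\dots,E_m$ be the exceptional prime divisors and let $Z\subset X$ be the image of their union. Then $\dim Z\le1$, and $g$ is an isomorphism over $X\setminus Z$.

Let $\gamma\neq0$ and $g_*\gamma=0$. If $w$ is a cycle on $Y$, then $T_\gamma(w)$ is naturally a cycle class on $g^{-1}\bigl(Z\cap g(\operatorname{Supp}w)\bigr)$. It follows that the projection
$$\varepsilon\colon A_g\to N^0(Y)_{\mathbb K}=\mathbb K$$
is a homomorphism, and that $a*\mathrm{pt}=\varepsilon(a)\,\mathrm{pt}$ in $A_g$. We call $\varepsilon$ the *main point*.

**(3.1) Theorem.** *The map $g^*$ identifies $N^*(X)_{\mathbb K}$ with the local factor of $A_g$ at the main point. The resulting projection $A_g\to N^*(X)_{\mathbb K}$ sends the $E_i$ and $N^{\ge2}(Y)$ into $N^{\ge2}(X)_{\mathbb K}$.*

The class $\mathrm{pt}$ lies in this local factor, and every nonzero ideal of $N^*(X)_{\mathbb K}$ contains $\mathrm{pt}$. So the map is injective. We first prove surjectivity for $\mathbb P^3$.

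**(3.2) Lemma.** *Let $X=\mathbb P^3$ and let $H$ be a plane. Let $A_t$ be the algebra (2.6) attached to $Y\to\mathbb P^3\to\operatorname{Spec}k$, and let $B$ be its local factor at the main point of the special fiber. Then $B$ is a discrete valuation ring with uniformizer $H$. In particular, $B/tB=N^*(\mathbb P^3)_{\mathbb K}$.*

*Proof.* Let $w\in N^{>0}(Y)$. Both $H*\mathrm{pt}$ and $\mathrm{pt}*w$ vanish at $t=0$, so we can write
$$H*\mathrm{pt}=tu,\qquad \mathrm{pt}*w=tv.$$
By associativity, $u*w=H*v$.

At $t=0$, the $N^0$-component of $u$ counts the stable maps of $H$-degree $1$ through two general points. The line through two general points of $\mathbb P^3$ does not meet $Z$. So there is exactly one such map, and it counts as it does on $\mathbb P^3$. Hence $u$ is a unit of $B$.

Therefore $t$ and all $w\in N^{>0}(Y)$ lie in $HB$. These elements generate the maximal ideal. As $B$ is finite and flat over $\mathbb K[[t]]$, it is a discrete valuation ring, and $B/tB$ is generated by $H$. ∎

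**(3.3) Proof of Theorem (3.1).** We restate the assertion in a form which is local on $X$ and then transfer it to $\mathbb P^3$.

**(3.3.1)** Let $J_2\subset A_g$ be spanned by $N^{\ge2}(Y)$ and all the $E_i$. Let $J_1\subset J_2$ be spanned by $N^{\ge2}(Y)$ and those $E_i$ which are contracted to points.

Both are ideals by (2.5.1). For $J_1$, note that $N^2(Y)$ is spanned by general complete intersection curves. Such a curve $w$ meets $\bigcup E_i$ in a finite set, so $T_\gamma(w)$ is supported over finitely many points of $X$. Taking orthogonal complements, we get a chain of ideals
$$0\subset J_2^\perp\subset J_1^\perp\subset J_1\subset J_2\subset A_g .$$

The quotient $A_g/J_2=N^*(X)_{\mathbb K}/N^{\ge2}(X)_{\mathbb K}$ is supported at $\varepsilon$. This shows that the second assertion of (3.1) follows from the first. The module $J_2^\perp$ is dual to $A_g/J_2$, so these two pieces together contribute $2+2\rho(X)$ to the multiplicity of $\varepsilon$. Also $J_1^\perp/J_2^\perp$ is dual to $J_2/J_1$. Hence the theorem holds for $g$ if and only if $\varepsilon$ lies in the support of neither
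$$M:=J_2/J_1\qquad\text{nor}\qquad J_1/J_1^\perp .$$

For a closed point $x\in X$, let $V_x$ be the span of the $E_i$ contracted to $x$. By the negativity lemma, the curves in $g^{-1}(x)$ span the dual space $V_x^\vee$. Therefore
$$J_1/J_1^\perp=\bigoplus_x M_x,\qquad M_x=V_x\oplus V_x^\vee,$$
where $M_x$ is the submodule spanned by the cycles in $g^{-1}(x)$.

The algebra $A_g$ is generated by the $E_i$ and by the nilpotent elements of $g^*N^1(X)$. So $\varepsilon$ is outside the support of a finite module if and only if the operators $E_i*$ have no common kernel on it.

**(3.3.2)** The following construction is a case of Gabber's presentation lemma. Choose a finite set $\Sigma\subset Z$ which meets every component of $Z$ and contains every $x$ with $V_x\ne0$. A general finite linear projection $\eta\colon X\to\mathbb P^3$ is étale at $\Sigma$ and satisfies $\eta^{-1}(\eta(x))\cap Z=\{x\}$ for all $x\in\Sigma$.

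Since $X$ is smooth, $Y$ is the blow-up of an ideal $I$ whose zero scheme $\mathcal Z$ has support $Z$. Over a neighborhood $U_0$ of $\eta(\Sigma)$, the map $\mathcal Z\to\mathbb P^3$ is a closed embedding and $\eta$ is étale along $Z$. Let $I_0\subset\mathcal O_{U_0}$ be the ideal of the image.

A section of a separated étale morphism is open and closed. So there is a neighborhood $U\subset\eta^{-1}(U_0)$ of $Z\cap\eta^{-1}(U_0)$, étale over $U_0$, such that $I_0\mathcal O_U=I|_U$. Then
$$g^{-1}(U)=U\times_{U_0}\operatorname{Bl}_{I_0}U_0 .$$
In particular, $\operatorname{Bl}_{I_0}U_0$ is smooth. By (2.3), it is the part over $U_0$ of a birational morphism $g_0\colon Y_0\to\mathbb P^3$ with $Y_0$ smooth and projective.

**(3.3.3)** The étale map $g^{-1}(U)\to g_0^{-1}(U_0)$ is an isomorphism on the exceptional loci. Every $E_i$ meets $g^{-1}(U)$ and so corresponds to an exceptional divisor $E_i^0$ of $g_0$. The other exceptional divisors of $g_0$ lie over $\mathbb P^3\setminus U_0$. Call them *extra*.

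A contracted curve class is determined by its degrees on the exceptional divisors. By (2.4)(1), the stacks of nonconstant stable maps into fibers over $U$ and over $U_0$ are therefore identified, together with their curve classes, evaluation maps and virtual classes.

Let $M^0$ and $M^0_y$ be the modules (3.3.1) for $g_0$. The extra divisors span a submodule of $M^0$. Let $\overline M{}^0$ be the quotient. The entries of the matrix of $E_i*$ on $M$ are determined by the coefficients of the divisors $E_l$ in the cycles $T_\gamma(E_j)$, and these can be computed over $U$. So this matrix equals the matrix of $E_i^0*$ on $\overline M{}^0$. In the same way, the matrix of $E_i*$ on $M_x$ equals that of $E_i^0*$ on $M^0_{\eta(x)}$. The extra divisors act by zero on $\overline M{}^0$ and on $M^0_{\eta(x)}$, because they are disjoint from $g_0^{-1}(U_0)$.

All these entries lie in the ring of series supported on classes of effective curves contracted over $U$. It is a common subring of the rings $\Lambda$ of $Y$ and of $Y_0$. Having no common kernel is a condition on the rank of a matrix over this subring. It holds for $g_0$ by (3.2) and (3.3.1), hence it holds for $g$. ∎

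**(3.4) Corollary.** *Assume that $g$ is a composition of blow-ups with smooth centers. Then every point of $A_g$ other than the main point has multiplicity at most $2$. If moreover $X=\mathbb P^3$, then every point of $A(Y)$ has multiplicity at most $2$.*

*Proof.* Write $g$ as $Y=X_n\to\dots\to X_0=X$ with $\rho(X_{i+1})=\rho(X_i)+1$, and let $g_i\colon Y\to X_i$ be the induced maps. We prove the first assertion for $A_{g_i}$ by descending induction on $i$. The algebra $A_{g_n}$ has only the main point.

By (3.1), the main point of $A_{g_i}$ has multiplicity $2+2\rho(X_i)$. It specializes to the main point of $A_{g_{i+1}}$, whose multiplicity is larger by $2$. So any other point with the same specialization has multiplicity at most $2$. The remaining points have multiplicity at most $2$ by the induction hypothesis and (2.6).

Now let $X=\mathbb P^3$. The generic fiber of the ring $B$ in (3.2) is a field of characteristic zero. Hence the points of $A(Y)$ which specialize to the main point of $A_g$ have multiplicity $1$. The others have multiplicity at most $2$ by the first assertion. ∎

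## 4. Lines in the fibers

**(4.1) Notation.** In Sections 4–6, $\pi\colon X\to S$ is a standard conic bundle such that $X$ is separably rationally connected and $\Delta\ne0$. We fix a birational morphism $g\colon Y\to X$ from a smooth projective threefold, keep the notation of Section 3, and put $f:=\pi\circ g$.

Let $\ell\in N_1(X)$ be the class of a line in a degenerate fiber. Then $h\cdot\ell=1$, and the general fiber of $f$ has class $2g^*\ell$.

It can happen that every line meets $Z$. The next proposition shows that this does not affect the count of lines. It is a virtual push-forward statement (cf. [Man12]).

**(4.2) Proposition.** *Let $g_*\gamma=\ell$ and $c_1\cdot\gamma=1$. Put $\delta=1$ if $\gamma=g^*\ell$, and $\delta=0$ otherwise. Then*
$$g_*\mathrm{ev}_*[\overline M_1(Y,\gamma)]^{\rm vir}=\delta\,\pi^*\Delta\quad\text{in }N^1(X).$$

*Proof.* **(4.2.1)** The stack $F:=\overline M_0(X,\ell)$ is the scheme of lines in the fibers. In the Grassmann bundle of planes $\mathcal W\subset\mathcal E$, it is the zero scheme of a section of $\operatorname{Sym}^2(\mathcal W^\vee)\otimes\mathcal L$. It is finite over $S$ with image $\operatorname{Supp}\Delta$, so it has pure dimension $1$.

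Put $l=c_1(\mathcal L)$ and $w_i=c_i(\mathcal W^\vee)$. Then $[F]=(l+w_1)(l^2+2lw_1+4w_2)$, and the push-forward of this class to $S$ is $6l+4c_1(\mathcal E^\vee)=2\Delta$. The universal line over $F$ pushes forward to a vertical divisor on $X$, which is of the form $\pi^*\Delta'$ by (2.2). Intersecting with $h$ and pushing forward to $S$, we get $2\Delta'\equiv2\Delta$.

Let $\mu\colon\overline M_0(Y,\gamma)\to F$ be the natural proper map. Each stable map of class $\gamma$ has degree one over its image line. So by (2.4)(2) it suffices to prove the equality of $1$-cycles
$$\mu_*[\overline M_0(Y,\gamma)]^{\rm vir}=\delta\,[F].$$

**(4.2.2)** Let $C_0$ be a general line in a given component of $F$. It is not contained in $Z$. Through a point of $C_0\setminus Z$ there is a smooth very free rational curve disjoint from $Z$ [Kol96, IV.3.9, II.3.7].

By the comb lemma ([GHS03, Lemma 2.6], [AK03, Th. 27]), we can attach to $C_0$ small deformations $C_1,\dots,C_r$ of this curve so that the normal bundle of the comb $C=\bigcup_{j\ge0} C_j$ is globally generated and has no $H^1$. The teeth $C_1,\dots,C_r$ are very free and disjoint from $Z$. Mark three general points on $C_0$ and two on each tooth, and put $n=2r+3$.

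The point $[C]$ has a smooth connected neighborhood $U$ in $\overline M_n(X,[C])$, which is a scheme. Since the normal bundle is globally generated and $\operatorname{codim}Z\ge2$, the general curve in $U$ is disjoint from $Z$.

Put $\gamma'=\gamma+\sum_{j\ge1} g^*[C_j]$, and let $\mu'\colon\overline M_n(Y,\gamma')\to\overline M_n(X,[C])$ be the natural map. The virtual dimension of its source is $\dim U$. Over the curves disjoint from $Z$, the map $\mu'$ is an isomorphism if $\delta=1$ and has empty fibers if $\delta=0$. Hence
$$\mu'_*[\overline M_n(Y,\gamma')]^{\rm vir}\big|_U=\delta\,[U]. \tag{4.2.3}$$

Let $\iota\colon\overline M_{0,r+3}\to\overline M_{0,n}$ be the boundary stratum given by the dual tree of $C$, and let $U_\iota\subset U$ be its preimage. After shrinking $U$, the scheme $U_\iota$ parametrizes combs whose teeth are very free, and whose teeth and marked points avoid $Z$. The map $\lambda\colon U_\iota\to F$ which takes a comb to its handle is smooth, because the teeth are free. In particular, $U_\iota$ has codimension $r$ in $U$, so
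$$\iota^![U]=[U_\iota]=\lambda^*[F].$$

The teeth and the marked points lift uniquely to $Y$. Therefore $\mu'^{-1}(U_\iota)=U_\iota\times_F\overline M_0(Y,\gamma)$. By (2.4)(2) and (2.4)(3), the restriction of $\iota^![\overline M_n(Y,\gamma')]^{\rm vir}$ to this stack is the flat pull-back of $[\overline M_0(Y,\gamma)]^{\rm vir}$. Applying $\iota^!$ to (4.2.3), we obtain
$$\lambda^*\mu_*[\overline M_0(Y,\gamma)]^{\rm vir}=\delta\,\lambda^*[F].$$
This is an equality of cycles of top dimension on $U_\iota$. It proves the required equality along the chosen component of $F$. ∎

## 5. The quantum algebra over the base surface

We keep the notation of (4.1). Put
$$q:=Q^{g^*\ell},\qquad R:=N^*(S),\qquad\Gamma:=K_S+\tfrac12\Delta,$$
and let $\mathbb K_f$ be the fraction field of $\Lambda_f$. For $Y=X$ and $k=\mathbb C$, the results of this section are contained in [CKPZ26, §3].

**(5.1)** Let $J\subset A_f$ be the annihilator of $f^*\mathrm{pt}_S$. It is spanned by $N^{\ge2}(Y)$ and the divisors of degree zero on the general fiber. It contains all cycles which do not dominate $S$, and $A_f/J$ has basis $1,h$.

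Only the multiples of the fiber class can contribute to $h*h$ modulo $J$. For the $d$-th multiple, the virtual class of $\overline M_1$ has dimension $2d+1$, so only $d=1$ contributes. Thus
$$h*h\equiv4q^2\pmod J. \tag{5.1.1}$$
We get two points $\varepsilon_\pm$ of $A_f$, defined over $\Lambda_f$, with $\varepsilon_\pm(J)=0$ and $\varepsilon_\pm(h)=\pm2q$.

**(5.2) Proposition.** *The map $f^*$ identifies $R_{\mathbb K}$ with the local factor of $A_f$ at each of the points $\varepsilon_\pm$. These two points are the only ones which specialize to the main point of $A_g$.*

*Proof.* The ideal generated by $f^*\mathrm{pt}_S$ is isomorphic to $A_f/J$. So $\mathrm{pt}_S$ has nonzero image in both factors, and $R_{\mathbb K}$ embeds in both.

Apply (2.6) with $H=h$. Since $\tau(q)=tq$, both points specialize to the main point of $A_g$. By (3.1), the latter has multiplicity $\dim N^*(X)=2\dim R$. Both assertions follow. ∎

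The factor at $\varepsilon_-$ is defined over $\mathbb K_f$. Let
$$\psi\colon N^*(Y)\otimes\mathbb K_f\to R\otimes\mathbb K_f$$
be the projection to it. For a divisor $D$ on $Y$, let $a(D)\in N^1(S)\otimes\mathbb K_f$ be the component of $\psi(D)$ in codimension one.

**(5.3) Proposition.** $a(c_1)=-\Gamma$.

*Proof.* **(5.3.1)** We first show that $\partial_h\,a(c_1)=0$. Choose $P\in\operatorname{Sym}^2N^1(S)$ representing $\mathrm{pt}_S$. Using $P$, regard $\psi(D)$ as a polynomial in $N^1(S)$ with coefficients in $\mathbb K_f$. Then $F_D:=D-\psi(D)$ lies in the ideal of (2.7) for our factor.

The elements of $N^1(S)$ have zero bracket with $\mathbb K_f$. Hence
$$\{F_D,F_{D'}\}=\partial_{D'}\psi(D)-\partial_D\psi(D').$$
By (2.7) this vanishes in $R\otimes\mathbb K_f$, so $\partial_Da(D')=\partial_{D'}a(D)$. Similarly, $\theta F_D$ vanishes in $R\otimes\mathbb K_f$, which gives $\partial_{c_1}a(D)=0$. Therefore $\partial_ha(c_1)=\partial_{c_1}a(h)=0$.

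The embedding $\tau\colon\mathbb K_f\to\mathbb K((t))$ takes $\partial_h$ to $t\,d/dt$. So $\tau a(c_1)$ does not depend on $t$, and it suffices to compute it up to $O(t)$.

**(5.3.2)** Let $\mathcal M$ be the local factor of $A_{f,t}$ at the main point of $A_g$. By (3.1), $\mathcal M/t\mathcal M=N^*(X)_{\mathbb K}$. So by (2.2), $\mathcal M$ is free over $R_{\mathbb K}[[t]]$ with basis $1,h$. Write
$$h*h=\alpha h+\beta\quad\text{in }\mathcal M,$$
and let $\alpha_i,\beta_i$ be the components of $\alpha,\beta$ in $N^i(S)_{\mathbb K}[[t]]$. By (5.1.1), $\alpha_0=0$ and $\beta_0=4t^2q^2$.

By (2.2.2) and (2.5.1), in $A_{f,t}$ we have
$$h*h=-\tfrac12\Delta\cdot h+c_0\,\mathrm{pt}_S+tw+O(t^2),\qquad w=\sum_{g_*\gamma=\ell}Q^\gamma\,\mathrm{ev}_*[\overline M_1(Y,\gamma)]^{\rm vir}.$$
The class $w$ has no component in $N^0(Y)$. By (4.2) and the second assertion of (3.1), its image in $N^*(X)_{\mathbb K}$ is $q\Delta$ modulo $N^{\ge2}(X)_{\mathbb K}$. Hence
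$$\alpha_1=-\tfrac12\Delta+O(t),\qquad\beta_1=tq\Delta+O(t^2).$$

After base change by $\tau$, the map $\psi$ factors through $\mathcal M[t^{-1}]$ and sends $h$ to $-2tq+\tau a(h)$ modulo $N^2(S)$. The codimension one part of the relation $h*h=\alpha h+\beta$ becomes
$$-4tq\cdot\tau a(h)=-2tq\,\alpha_1+\beta_1 .$$
Thus $\tau a(h)=-\frac12\Delta+O(t)$.

Finally, write an exceptional divisor as $E_i=\alpha'h+\beta'$ in $\mathcal M$. By (3.1), $\alpha'_0$ and $\beta'_1$ are $O(t)$. So
$$\tau a(E_i)=\alpha_0'\,\tau a(h)-2tq\,\alpha_1'+\beta_1'=O(t).$$
Since $c_1$ differs from $h-K_S$ by an exceptional divisor, $\tau a(c_1)=-K_S-\frac12\Delta+O(t)$. ∎

## 6. The case where $2K_S+\Delta$ is nef

The main result of this section is the following. For $Y=X$ and $k=\mathbb C$, compare [CKPZ26].

**(6.1) Theorem.** *In the notation of (4.1), assume that $\Gamma$ is nef. Then $A(Y)$ has a point of multiplicity $\rho(S)+2$.*

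*Proof.* We lift the factor at $\varepsilon_-$ to the full quantum algebra and construct a grading on it whose weights are at most $2$.

**(6.1.1)** For $\beta\in N_1(S)$, let $\Lambda_\beta\subset\Lambda$ consist of the series supported on the classes with $f_*\gamma=\beta$. It is nonzero only for integral $\beta\in\overline{NE}(S)$. Put
$$\Lambda'_\beta:=\Lambda_\beta\otimes_{\Lambda_f}\mathbb K_f,\qquad\Lambda':=\prod_\beta\Lambda'_\beta,\qquad\mathfrak a_n:=\prod_{L\cdot\beta\ge n}\Lambda'_\beta,$$
where $L$ is an ample divisor on $S$. Only finitely many $\beta$ of each degree occur.

The ring $\Lambda'$ is a domain containing $\Lambda$, and it is complete for the filtration $\mathfrak a_n$. It is local, with maximal ideal $\mathfrak a_1$ and residue field $\mathbb K_f$. The derivations $\partial_D$ extend to it. For $D\in N^1(S)$, the derivation $\partial_D$ acts on $\Lambda'_\beta$ as the scalar $D\cdot\beta$.

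By completeness, the factor at $\varepsilon_-$ lifts to a direct factor $B$ of the full quantum algebra $N^*(Y)\otimes\Lambda'$. It is free over $\Lambda'$, and $B/\mathfrak a_1B=R\otimes\mathbb K_f$. If $D_1,\dots,D_\rho$ is a basis of $N^1(S)$ and $P$ is as in (5.3.1), then $1,D_1,\dots,D_\rho,P$ is a basis of $B$.

**(6.1.2)** Expand the image of $c_1$ in this basis. We get a polynomial $\Phi\in\Lambda'[D_1,\dots,D_\rho]$ of degree at most $2$ such that $c_1-\Phi\in I_B$. By (5.3), the linear part of $\Phi$ is $-\Gamma$ modulo $\mathfrak a_1$.

By (2.7), the derivation
$$\xi:=\theta-\{c_1-\Phi,\ \cdot\ \}$$
preserves $I_B$, so it acts on $B$. From the definitions,
$$\xi(c)=\sum_i\frac{\partial\Phi}{\partial D_i}\,\partial_{D_i}c\quad(c\in\Lambda'),\qquad\xi(D_j)=D_j-\partial_{D_j}\Phi,$$
where $\partial_{D_j}\Phi$ is obtained by applying $\partial_{D_j}$ to the coefficients. In particular, $\xi$ preserves each $\mathfrak a_nB$, and $\xi(D_j)\equiv D_j$ modulo $\mathfrak a_1B$.

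Consider the action of $\xi$ on
$$\mathfrak a_nB/\mathfrak a_{n+1}B=\bigoplus_{L\cdot\beta=n}\Lambda'_\beta\otimes R .$$
For $c\in\Lambda'_\beta$ and $v\in N^i(S)$, the formulas above give
$$\xi(c\otimes v)\equiv(i-\Gamma\cdot\beta)\,c\otimes v\pmod{\Lambda'_\beta\otimes N^{>i}(S)} .$$
Since $\Gamma$ is nef, $i-\Gamma\cdot\beta\le2$.

**(6.1.3)** It follows that on $B_n:=B/\mathfrak a_nB$ the operator $\xi$ is annihilated by a polynomial whose roots are rational numbers not exceeding $2$. So $B_n$ is a finite direct sum of generalized eigenspaces,
$$B_n=\bigoplus_{w\le2}B_n^{(w)}.$$
As $\xi$ is a derivation, this is a grading of the ring $B_n$. The gradings are compatible as $n$ varies, and on $B_1=R\otimes\mathbb K_f$ we get the grading by codimension.

Let $D_j'\in B=\varprojlim B_n$ be the component of $D_j$ of weight $1$. Then $D_j'\equiv D_j$ modulo $\mathfrak a_1B$. Moreover $(D_j')^3=0$, because the weight $3$ does not occur. By Nakayama's lemma, $B$ is generated over $\Lambda'$ by these nilpotent elements. Hence $B$ stays local after extension of scalars to any field containing $\Lambda'$. Its rank is $\rho(S)+2$. ∎

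**(6.2) Corollary.** *If $X\to S$ is a standard conic bundle and $2K_S+\Delta$ is nef, then $X$ is not rational.*

*Proof.* Assume that $X$ is rational. Then $X$ is separably rationally connected. So is $S$, because $\pi$ is generically smooth. Thus $K_S$ is not nef, and $\Delta\ne0$.

By (2.3), there is a composition of smooth blow-ups $Y\to\mathbb P^3$ with a birational morphism $Y\to X$. By (6.1), $A(Y)$ has a point of multiplicity $\rho(S)+2\ge3$. This contradicts (3.4). ∎

**(6.3) Proof of Theorem (1.4).** As in (6.2), both discriminants are nonzero. Choose a composition of smooth blow-ups $g'\colon Y\to X'$ with a birational morphism $Y\to X$, and let $f'\colon Y\to S'$ be the induced map.

By (3.4), (5.2) and (2.6), every point of $A_{f'}$ has multiplicity at most $\rho(S')+2$. By (2.6) the same is true of $A(Y)$. Now (6.1) gives $\rho(S)\le\rho(S')$, and we conclude by symmetry. ∎

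## 7. The case where $2K_S+\Delta$ is not nef

In characteristic zero the following contraction is classical (see [Isk87], [Pro18]). We give a proof which also covers non-reduced discriminants.

**(7.1) Proposition.** *Let $\pi\colon X\to S$ be a standard conic bundle, and let $C\subset S$ be an irreducible curve with $C^2<0$ and $(2K_S+\Delta)\cdot C<0$. Then $C$ is a $(-1)$-curve and $\Delta\cdot C\in\{0,1\}$. If $\sigma\colon S\to S'$ is its contraction, then $\pi$ agrees over $S\setminus C$ with a standard conic bundle $X'\to S'$, whose discriminant is $\sigma_*\Delta$.*

*Proof.* Once $C$ is known to be a $(-1)$-curve, it is enough to extend $\phi$ over the point $s=\sigma(C)$ so that it is nonzero at $s$ and defines a smooth threefold. Indeed, the preimages of irreducible curves then remain irreducible.

**(7.1.1) Case: $C\not\subset\operatorname{Supp}\Delta$.** Then $\Delta\cdot C\geq0$ and $K_S\cdot C<0$. So $C$ is a $(-1)$-curve and $\Delta\cdot C\le1$. Reflexive sheaves on $S'$ are locally free, so $\mathcal E$, $\mathcal L$ and $\phi$ extend from $S'\setminus\{s\}$ to $S'$. The discriminant has multiplicity $\Delta\cdot C\le1$ at $s$. In particular, $\phi$ does not vanish at $s$.

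Suppose that $X'$ is singular at a point over $s$, say $(0:0:1)$. In the notation of (2.2) we then have $d,e\in\mathfrak m_s$ and $c\in\mathfrak m_s^2$. So (2.2.1) lies in $\mathfrak m_s^2$, a contradiction.

**(7.1.2)** From now on $C\subset\operatorname{Supp}\Delta$. Let $w$ be a local equation of $C$.

Over $k(C)$ the form $\phi$ is not a product of linear forms. Indeed, non-proportional factors would make $\pi^{-1}(C)$ reducible. Proportional factors would give $\phi=ax^2+w\phi_1$, and $X$ would be singular along $x=w=\phi_1=0$.

By Tsen's theorem the conic has a $k(C)$-point. It is not a smooth point, since otherwise its tangent line would be a component of the conic. Let $\nu\colon\tilde C\to S$ be the normalization of $C$. This point defines a line subbundle $\mathcal R\subset\nu^*\mathcal E$, and $\phi$ descends to a form $\bar\phi$ on $\bar{\mathcal E}:=\nu^*\mathcal E/\mathcal R$ which is anisotropic over $k(C)$. Put
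$$d_3:=\deg\nu^*\mathcal L-2\deg\mathcal R,\qquad \bar d:=2\deg\nu^*\mathcal L-2\deg\bar{\mathcal E},$$
so that $\Delta\cdot C=d_3+\bar d$.

The map $\tilde C\to X$ defined by $\mathcal R$ passes through singular points of the fibers. As $X$ is smooth, the differential of its equation gives a nowhere vanishing map $\mathcal R^{2}\otimes\nu^*\mathcal L^{-1}\to\nu^*\Omega_S$. Its composition with $\nu^*\Omega_S\to\Omega_{\tilde C}$ is zero. Let $\mathcal I\subset\Omega_{\tilde C}$ be the image of $\nu^*\Omega_S$. We obtain an exact sequence
$$0\to\mathcal R^{2}\otimes\nu^*\mathcal L^{-1}\to\nu^*\Omega_S\to\mathcal I\to0 .$$
Hence $K_S\cdot C=\deg\mathcal I-d_3$. If $C$ is smooth, then $d_3=C^2$.

Near a smooth point of $C$, choose a basis of $\mathcal E$ whose third vector spans $\mathcal R$ along $C$. Then
$$\phi=\phi_0(x,y)+wz\,(c'z+d'y+e'x),\qquad\phi_0|_C=\bar\phi,\quad c'\text{ a unit}. \tag{7.1.3}$$

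**(7.1.4) Claim.** $C\simeq\mathbb P^1$.

Suppose first that $\bar\phi$ has nonzero discriminant. By (7.1.3) and (2.2.1), $C$ has multiplicity one in $\Delta$. Then
$$0>(2K_S+\Delta)\cdot C=2(K_S+C)\cdot C-C^2+(\Delta-C)\cdot C>2(K_S+C)\cdot C,$$
so $p_a(C)=0$.

Otherwise $p=2$, the bilinear form of $\phi$ vanishes along $C$, and locally $\bar\phi=\bar ax^2+\bar by^2$. Since $\bar\phi$ is anisotropic, $\bar a/\bar b$ is not a square in $k(C)$. So $\bar a\,d\bar b-\bar b\,d\bar a\ne0$. These expressions patch to a section of $\Omega_{\tilde C}\otimes\nu^*\mathcal L^{2}\otimes(\det\bar{\mathcal E})^{-2}$.

Both $\bar a$ and $\bar b$ have the form $\sum\nu^*(a_i)\,u_i^2$ with $a_i\in\mathcal O_S$ and $u_i\in\mathcal O_{\tilde C}$. Their differentials therefore lie in $\mathcal I$, and $\deg\mathcal I+\bar d\ge0$. This means that $\Delta\cdot C\ge-K_S\cdot C$. Hence $K_S\cdot C<0$, and $C$ is a $(-1)$-curve. The claim is proved.

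**(7.1.5)** Write $\bar{\mathcal E}=\mathcal A_1\oplus\mathcal A_2$ and put $d_i=\deg\mathcal L|_C-2\deg\mathcal A_i$. The numbers $d_1,d_2,d_3$ have the same parity. Since $\bar\phi$ is anisotropic, $d_1,d_2\ge0$. They are not both zero, because a binary form with constant coefficients is isotropic. So $\bar d=d_1+d_2\ge2$. Now
$$0>(2K_S+\Delta)\cdot C=-4-C^2+\bar d$$
gives $C^2=-1$, $d_1=d_2=1$ and $\Delta\cdot C=1$.

After twisting $\mathcal E$ by a line bundle, we may assume that $\mathcal L|_C=\mathcal O(1)$, $\bar{\mathcal E}=\mathcal O^{\oplus2}$ and $\mathcal R=\mathcal O(1)$. Let $\mathcal E'\subset\mathcal E(C)$ be the preimage of $\mathcal R(C)$. By (7.1.3), $\phi$ extends to a form $\phi'\colon\mathcal E'\to\mathcal L(C)$, given locally by
$$\phi'=c'z'^2+w\,\phi_0(x,y)+wz'(d'y+e'x).$$

The bundle $\mathcal E'|_C$ is an extension of $\mathcal R(C)=\mathcal O$ by $\bar{\mathcal E}$, so it is trivial. The bundle $\mathcal L(C)|_C$ is trivial too. Hence $\mathcal E'$, $\mathcal L(C)$ and $\phi'$ descend to $S'$.

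Choose a basis near $s$ whose first two vectors span $\bar{\mathcal E}$ along $C$, and let $u,v$ be local coordinates at $s$. The fiber over $s$ is the double line $z'^2=0$, and
$$\phi'(x,y,0)\equiv u\,\phi_1(x,y)+v\,\phi_2(x,y)\pmod{\mathfrak m_s^2}$$
for binary forms $\phi_1,\phi_2$ over $k$. Comparing with the local formula for $\phi'$, we see that $\bar\phi=u\phi_1+v\phi_2$, where $(u:v)$ are now homogeneous coordinates on $C$. As $\bar\phi$ is anisotropic, $\phi_1$ and $\phi_2$ have no common zero. So $X'$ is smooth along the fiber over $s$. ∎

**(7.2) Proof of Theorem (1.2).** If $2K_S+\Delta$ is pseudo-effective and has negative degree on an irreducible curve $C$, then $C^2<0$. By (7.1) we can contract $C$. This preserves the birational class of $X$ and the pseudo-effectivity of $2K_S+\Delta$, and it lowers $\rho(S)$. After finitely many steps $2K_S+\Delta$ is nef, and (6.2) applies. ∎

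## 8. The rationality criterion

In this section we deduce Theorem (1.3). The constructions are classical (cf. [Isk87]); we check that they work for every $p$.

**(8.1) Lemma.** *Let $\kappa$ be the field of rational functions in one variable over $k$. Let $\phi\colon\mathcal E\to\mathcal L$ be a ternary quadratic form on $\mathbb P^1_\kappa$ whose discriminant is nonzero and has degree at most $3$. Then the function field of its generic conic is rational over $\kappa$.*

*Proof.* If the generic conic has a point, there is nothing to prove. Otherwise split $\mathcal E=\bigoplus\mathcal A_i$ and put $d_i=\deg\mathcal L-2\deg\mathcal A_i$. These numbers are nonnegative, have the same parity, and their sum is at most $3$. Let $s$ be a coordinate on $\mathbb P^1_\kappa$.

The case $(0,0,0)$ is excluded by Tsen's theorem. In the case $(1,1,1)$ the equation is linear in $s$ and can be solved for $s$. In the case $(0,0,2)$, putting $z=1$ gives a geometrically integral quadric in $\mathbb A^3_{x,y,s}$. It has a smooth $\kappa$-point by Tsen's theorem applied to a smooth fiber, so it is rational. ∎

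**(8.2) Proof of Theorem (1.3).** The first assertion follows from (1.2). Assume that $|2K_S+\Delta|=\emptyset$. For a contraction as in (7.1), put $m=\Delta\cdot C\in\{0,1\}$ and $\Delta'=\sigma_*\Delta$. Then
$$2K_S+\Delta=\sigma^*(2K_{S'}+\Delta')+(2-m)C,\qquad p_a(\Delta')=p_a(\Delta).$$
So $|2K_{S'}+\Delta'|=\emptyset$, and we may assume that $S$ contains no curve as in (7.1).

Suppose that $\Gamma=K_S+\frac12\Delta$ is nef. Then $\Delta\ne0$ because $S$ is rational, and so $h^2(2\Gamma)=h^0(-\Gamma-\frac12\Delta)=0$. By Riemann–Roch,
$$h^0(2\Gamma)\ge1+\Gamma\cdot(\Gamma+\tfrac12\Delta)\ge1,$$
a contradiction.

Thus $\Gamma\cdot z<0$ for a generator $z$ of some extremal ray of $\overline{NE}(S)$. This ray is not spanned by a curve of negative self-intersection, so $z$ is nef. Then $\Delta\cdot z\ge0$ and $K_S\cdot z<0$. By the classification of extremal rays on surfaces, there are two cases.

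**(8.2.1) Case: $S$ is a $\mathbb P^1$-bundle over $\mathbb P^1$ and $\Delta$ has degree at most $3$ on its fibers.** Then $X$ is rational by (8.1).

**(8.2.2) Case: $S=\mathbb P^2$ and $\deg\Delta\le5$.** If $\deg\Delta\le3$, apply (8.1) to the generic member of a pencil of lines.

If $\deg\Delta=4$, take the pencil of lines through a point $o\in\Delta$. The fiber over $o$ contains a line, given by a plane $W\subset\mathcal E\otimes k(o)$. On the generic member of the pencil, replace $\mathcal E$ by the subsheaf of sections whose value at $o$ lies in $W$. On this subsheaf $\phi$ takes values in $\mathcal L(-o)$, and the degree of the discriminant drops by one. So $X$ is rational by (8.1).

If $\deg\Delta=5$, we are in case (2) of the theorem. ∎
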